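\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Spin}{Spin}
\let\le\leqslant
\let\ge\geqslant
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\oa}{\overline\alpha}

\title{Measurable colourings for arbitrary sets of forbidden distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Davies showed that in dimension at least four, the ordinary and measurable chromatic numbers of Euclidean space agree for finitely many forbidden distances with rational squares. For a single distance this is also known in dimensions two and three. We remove the restrictions on the distances altogether: for every $d\ge2$ and every set $D\subseteq(0,\infty)$,
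\[
 \oa_D(\R^d)=m_D(\R^d)\qquad\text{and}\qquad \chi_D(\R^d)=\chi_D^{(m)}(\R^d).
\]
It follows that in any finite colouring of the plane, one colour class contains all sufficiently large distances. This disproves Bukh's conjecture on algebraically independent distances.

We also prove a local--global principle for colouring $K^d$, where $K$ is a real number field. It gives $\chi(\R^3)=\chi(\Q(\sqrt2)^3)$, confirming a conjecture of Davies, and $\chi(\R^2)=\chi(\Q(\sqrt n)^2)$ for every positive integer $n\equiv-1\pmod{100!}$.
\end{abstract}

\section{Introduction}

How many colours does $\R^d$ need if points at distance $1$ may never share a colour? For $d=2$ this is the Hadwiger--Nelson problem \cite{Soifer}. Seven colours suffice. De Grey \cite{deGrey} showed that five are necessary, and a recent preprint of OpenAI \cite{OpenAI} raises this to six. Starting with Falconer \cite{Falconer}, stronger lower bounds were for a long time available when the colour classes were assumed to be Lebesgue measurable, and Sz\'ekely \cite{Szekely} expected that this assumption could change the answer.

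Given $D\subseteq(0,\infty)$ and $X\subseteq\R^d$, join two points of $X$ when their distance lies in $D$. Let $\chi_D(X)$ be the chromatic number of this graph, taken to be $\infty$ if there is no finite colouring. Let $\oa_D(X)$ be the infimum of the independence ratios of its finite nonempty induced subgraphs. On the measurable side, $\chi_D^{(m)}(\R^d)$ is the least number of measurable independent sets that partition $\R^d$, and $m_D(\R^d)$ is the supremum of the upper densities
\[
 \limsup_{n\to\infty}\frac{\operatorname{vol}(A\cap[-n,n]^d)}{(2n)^d}
\]
of measurable independent sets $A$. For $D=\{1\}$ we write $\chi$, $\oa$, $\chi^{(m)}$ and $m_1$.

Davies \cite{Davies} proved that $\oa_D(\R^d)=m_D(\R^d)$ and $\chi_D(\R^d)=\chi_D^{(m)}(\R^d)$ when $d\ge4$, the set $D$ is finite, and its elements have rational squares. For $d\ge5$ he showed that $\Q^d$ has the same parameters as well.

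The lower dimensions have been approached through a rigidity theorem of OpenAI \cite[Theorem~2.3]{OpenAI} for random characters of the field of algebraic numbers. It is used in \cite{OpenAI} to turn a colouring of the plane into a measurable colouring that is proper almost everywhere. With \cite[Lemma~B.1]{Davies} this gives $\chi(\R^2)=\chi^{(m)}(\R^2)$. From the same theorem, Koshelev, Kupavskii and Voronov \cite{KKV} deduced that $\chi(\R^3)=\chi^{(m)}(\R^3)$, Li and Su \cite{LiSu} deduced that $\oa(\R^2)=m_1(\R^2)$, and Hoff, Hu and Liu \cite{HHL} obtained Fourier-analytic bounds for configurations with algebraic coordinates.

All of this concerns algebraic distances, and there was reason to think that some such restriction is needed. Bukh \cite{Bukh} conjectured that $\chi_D(\R^2)$ is finite whenever $D$ is algebraically independent; see also \cite[Conjecture~5.6]{DMP}. In contrast, $\chi_D^{(m)}(\R^2)=\infty$ for every unbounded $D$. Our main result shows that no restriction is needed.

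\begin{theorem}\label{thm:main}
For every $d\ge2$ and every set $D\subseteq(0,\infty)$,
\[
 \oa_D(\R^d)=m_D(\R^d)\qquad\text{and}\qquad\chi_D(\R^d)=\chi_D^{(m)}(\R^d).
\]
\end{theorem}

The range of dimensions is best possible. For $D=\{1,\sqrt2\}$ the graph on $\R$ is bipartite, but a measurable $2$-colouring would have periods $2$ and $1+\sqrt2$ and so would be constant almost everywhere.

The colouring statement holds in a stronger form, in which each colour has its own forbidden distances.

\begin{theorem}\label{thm:partition}
Let $d\ge2$ and let $A_1,\ldots,A_k$ be any partition of $\R^d$. There is a partition of $\R^d$ into Lebesgue measurable sets $B_1,\ldots,B_k$ such that, for each $c$, every positive distance occurring in $B_c$ also occurs in $A_c$.
\end{theorem}

Furstenberg, Katznelson and Weiss \cite{FKW} proved that a measurable planar set of positive upper density contains all sufficiently large distances. One of the sets $B_c$ has positive upper density, so we obtain the following.

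\begin{corollary}\label{cor:large}
In every finite colouring of $\R^2$, some colour class contains a pair of points at distance $r$ for every sufficiently large real number $r$.
\end{corollary}

Thus every unbounded algebraically independent set is a counterexample to Bukh's conjecture. Corollary~\ref{cor:large} extends the theorems on odd \cite{DaviesOdd}, prime and polynomial \cite{DMP} distances. It also extends \cite[Theorem~1.3]{Davies}, which treats distances with rational squares in $\R^4$.

We next turn to the arithmetic half of Davies's theorem. He showed that $\chi(\R^4)=\chi(\Q(\sqrt n)^4)$ for some $n$, conjectured the same in dimension three, and suspected that the plane needs a more complicated field. In Theorem~\ref{thm:local-global} we express the chromatic number of $K^d$, for any real number field $K$ and any $d\ge2$, as a measurable chromatic number over the completions of $K$ in which the sum of $d$ squares is anisotropic. The argument has the following consequence.

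\begin{theorem}\label{thm:fields}
Let $K\subset\R$ be a number field, and let $D\subseteq(0,\infty)$ be nonempty with $r^2\in\Q$ for all $r\in D$. Then
\[
 \oa_D(K^d)=m_D(\R^d)\qquad\text{and}\qquad\chi_D(K^d)=\chi_D^{(m)}(\R^d)
\]
in each of the following cases.
\begin{enumerate}[(i)]
\item $d\ge5$.
\item $d\in\{3,4\}$, and every completion of $K$ above $2$ has even degree over $\Q_2$.
\item $d=2$, the set $D$ is finite, and $-1$ is a square in every completion of $K$ above a prime $p\le P$. Here $P$ depends only on $D$, and $P=100$ suffices for $D=\{1\}$.
\end{enumerate}
\end{theorem}

Case (i) with $K=\Q$ and $D$ finite is due to Davies. Case (ii) proves his conjecture with an explicit field:
\[
 \chi(\R^3)=\chi(\Q(\sqrt2)^3)\qquad\text{and}\qquad\chi(\R^4)=\chi(\Q(\sqrt2)^4).
\]
For $d=3$ the condition in (ii) is sharp, since $\chi(K^3)=2$ whenever it fails.

If $n$ is positive and $n\equiv-1\pmod{100!}$, then $-n$ is a square in $\Q_p$ for every $p\le100$. Case (iii) therefore gives
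\[
 \chi(\R^2)=\chi(\Q(\sqrt n)^2).
\]
This answers the question in \cite{Davies} of whether a quadratic plane can need five colours. Since $\sqrt3\notin\Q(\sqrt n)$, it also shows that $\chi(\R^2)$ is attained by a triangle-free unit-distance graph.

We do not decide whether $\chi(\R^2)$ is $6$ or $7$. Our measurable colourings use the axiom of choice on a null set, and we do not know whether they can be made Borel.

\medskip

The outline of the proof is the one introduced in \cite{OpenAI} and followed in \cite{KKV}. One passes to an invariant random colouring of a countable set, discards the discontinuous part of its spectrum, and samples what remains. The difficulty is to show that the discarded part does not affect the forbidden distances.

Our main contribution is a rigidity theorem, Theorem~\ref{thm:rigidity}, which does this both over number fields and over fields containing arbitrary transcendental numbers. Over number fields we derive it from the positive entropy theorem of Einsiedler and Lindenstrauss \cite{EL}. We then reach the larger fields from the single case $\Q(i)$, using a short lemma on invariant random subspaces. The rigidity theorem of \cite{OpenAI} is not used, and is recovered as a special case.

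Section~\ref{sec:prelim} fixes notation and states our inputs. Sections~\ref{sec:number} and~\ref{sec:euclid} prove the two cases of the rigidity theorem. Section~\ref{sec:transfer} turns it into a transference theorem in every dimension, from which Section~\ref{sec:main} deduces Theorems~\ref{thm:main} and~\ref{thm:partition}. Sections~\ref{sec:local-global} and~\ref{sec:planes} prove the local--global principle and Theorem~\ref{thm:fields}. Appendix~\ref{app:extract} contains the sampling argument.

\section{Preliminaries and dynamical inputs}\label{sec:prelim}

We put $[k]:=\{1,\ldots,k\}$, and $q(x):=x\cdot x=x_1^2+\cdots+x_d^2$ over any commutative ring. The dual of an abelian group $G$ is $\widehat G$, and characters are denoted by $\theta$. For nonempty $X\subseteq\R^d$ we have
\begin{equation}\label{eq:easy}
 m_D(\R^d)\le\oa_D(\R^d)\le\oa_D(X),\qquad \chi_D(X)\le\chi_D(\R^d)\le\chi_D^{(m)}(\R^d).
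\end{equation}
The first inequality comes from averaging over the translates of a finite set \cite{LR}, and the others are immediate.

We work over two kinds of countable subfield of $\R$. A countable subfield is \emph{Euclidean} if it contains the square roots of its positive elements. Every countable set of reals lies in such a field.

For a number field $K\subset\R$ and a set $S$ of its places, let $\A_S$ be the restricted product of the completions $K_v$ with $v\in S$; see \cite{Weil} for background. A place $v$ is \emph{split} if $-1$ is a square in $K_v$, and $N$ denotes the set of places that are not split. Split places exist, so $K$ is dense in $\A_N$ by strong approximation.

An \emph{admissible pair} $(F,R)$ is either $(F,\R)$ with $F$ Euclidean, or $(K,\A_N)$ with $K\subset\R$ a number field. In both cases $F$ is dense in the second countable locally compact ring $R$. A character of the discrete group $F^n$ is \emph{tame} if it extends to a continuous character of $R^n$. Equivalently, its restriction to each coordinate axis is tame. The tame characters form a $\sigma$-compact subgroup of $\widehat{F^n}$.

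We identify $F^2$ with $F(i)\subset\C$. The rotation group
\[
 T_F:=\{u\in F(i):|u|=1\}
\]
acts on characters by $(u\theta)(z):=\theta(uz)$, and this action preserves tameness. We can now state our rigidity theorem.

\begin{theorem}\label{thm:rigidity}
Let $(F,R)$ be an admissible pair. Every $T_F$-invariant finite Borel measure on $\widehat{F(i)}$ that gives zero mass to the tame characters is a multiple of Haar measure.
\end{theorem}

When $F$ is the field of real algebraic numbers, this is \cite[Theorem~2.3]{OpenAI}.

Our main external input is the next theorem, which we state for $\Z^2$. A \emph{solenoid} is a compact connected abelian group whose dual embeds in a finite-dimensional rational vector space. An action is \emph{virtually cyclic} if some finite-index subgroup acts through the powers of a single element.

\begin{theorem}[Einsiedler, Lindenstrauss {\cite[Theorem~1.3]{EL}}]\label{thm:EL}
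Let $\Gamma\cong\Z^2$ act by automorphisms on a solenoid $X$, with no virtually cyclic factors, and let $\mu$ be an invariant ergodic probability measure. There are a finite-index subgroup $\Gamma'\le\Gamma$, a decomposition $\mu=\frac1J(\mu_1+\cdots+\mu_J)$ into $\Gamma'$-invariant ergodic probability measures, and $\Gamma'$-invariant closed subgroups $G_j\le X$ with the following properties. Each $\mu_j$ is invariant under translation by $G_j$, and every element of $\Gamma'$ has zero entropy on $X/G_j$ with respect to the image of $\mu_j$.
\end{theorem}

A \emph{stationary colouring} of an abelian group $G$ is a family of random variables $f_c(x)\ge0$, indexed by $c\in[k]$ and $x\in G$, with $\sum_cf_c(x)=1$ and with translation-invariant finite-dimensional distributions. Colour $c$ has \emph{density} $\E f_c(0)$ and \emph{correlation}
\[
 \phi_c(z):=\E f_c(0)f_c(z).
\]
The colouring \emph{avoids} $(C_1,\ldots,C_k)$ if $\phi_c$ vanishes on $C_c$ for every $c$. Throughout, the $C_c$ are symmetric subsets of $G\setminus\{0\}$. On a topological group, the colouring is \emph{continuous} if every $\phi_c$ is continuous. This is equivalent to uniform continuity of the maps $x\mapsto f_c(x)$ into $L^2$.

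When $G$ is countable and discrete, we identify a stationary colouring with its law on the compact metrizable space $\Omega:=\Delta^G$, where $\Delta\subset\R^k$ is the standard simplex. Bochner's theorem then gives unique \emph{spectral measures} $\sigma_c$ on $\widehat G$ with $\phi_c(z)=\int\theta(z)\,d\sigma_c(\theta)$.

The next two lemmas pass to stationary colourings and back.

\begin{lemma}\label{lem:stationary}
Let $G$ be a countable abelian group.
\begin{enumerate}[(a)]
\item If $G$ has a partition $A_1,\ldots,A_k$ with $(A_c-A_c)\cap C_c=\varnothing$ for all $c$, then it has a stationary colouring avoiding $(C_1,\ldots,C_k)$.
\item Let $\alpha$ be the infimum of the independence ratios of the finite nonempty induced subgraphs of the Cayley graph $\Cay(G,C)$. Then $\alpha$ is the largest density of the first colour in a stationary colouring avoiding $(C,\varnothing)$. It is attained by the indicator of a stationary random independent set.
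\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\Phi_n)$ be a F\o lner sequence in $G$, and let $x_n$ be uniform in $\Phi_n$. For (a), take a weak limit point of the laws of the partitions $(A_c-x_n)_c$. For (b), do the same with $I_n-x_n$, where $I_n$ is a largest independent subset of $\Phi_n$. The limit is a stationary independent set of density at least $\alpha$.

Conversely, suppose that a stationary colouring avoids $(C,\varnothing)$. For finite $S\subseteq G$, the set $\{x\in S:f_1(x)>0\}$ is almost surely independent, and its expected size is at least $|S|\,\E f_1(0)$. Hence $\E f_1(0)\le\alpha$.
\end{proof}

\begin{lemma}\label{lem:extract}
Let $G$ be a second countable locally compact abelian group with a continuous stationary colouring avoiding $(C_1,\ldots,C_k)$. Then $G$ has a partition into Haar measurable sets $B_1,\ldots,B_k$ with $(B_c-B_c)\cap C_c=\varnothing$ for all $c$. If $G=\R^d$, we may also require $B_1$ to have upper density at least $\E f_1(0)$.
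\end{lemma}

Here measurability refers to the completed Haar measure. The lemma is a variant of arguments in \cite{OpenAI,Davies,KKV}, and is proved in Appendix~\ref{app:extract}.

\section{Rigidity over number fields}\label{sec:number}

In this section we prove Theorem~\ref{thm:rigidity} for the pair $(K,\A_N)$. Put $L:=K(i)$, $T:=T_K$ and $\delta:=[L:\Q]$.

Let $\A_L$ be the adele ring of $L$, and fix a nontrivial character $\psi$ of $\A_L/L$. The map sending $\xi$ to $z\mapsto\psi(\xi z)$ identifies $X:=\widehat L$ with $\A_L/L$, and $T$ acts on it by multiplication. A point of $X$ is tame exactly when it has a representative $\xi$ that vanishes at all places of $L$ above split places of $K$. This representative is unique. In this section the absolute values $|\cdot|_w$ are normalized so that the product formula holds.

We first separate off the Haar component.

\begin{lemma}\label{lem:dichotomy}
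There are $u\in T$ and a finite place $w_0$ of $L$, with $|u|_{w_0}>1$, such that every $T$-invariant probability measure on $X$ is a convex combination of Haar measure and a $T$-invariant probability measure for which $u$ has zero entropy.
\end{lemma}

\begin{proof}
Choose distinct rational primes $p_1,p_2$ that split completely in $L$. Let $\mathfrak p_j$ be a prime of $L$ above $p_j$, let $\pi_j$ generate a positive power of $\mathfrak p_j$, and put $u_j:=\overline{\pi_j}/\pi_j\in T$. Since $\overline{\mathfrak p_j}\ne\mathfrak p_j$, taking valuations shows that $\Gamma:=\langle u_1,u_2\rangle$ is isomorphic to $\Z^2$. Take $u:=u_1$ and $w_0:=\mathfrak p_1$.

For $m\ge1$, the element $u^m$ has negative valuation at exactly one prime above $p_1$. As $p_1$ splits completely, there are $[L:\Q(u^m)]$ primes of $L$ above $\mathfrak p_1\cap\Q(u^m)$, and $u^m$ has negative valuation at each of them. Hence $\Q(u^m)=L$.

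The nontrivial algebraic factors of $X$ are dual to the nonzero $\Gamma$-invariant subgroups of $L$. The group $\Gamma$ acts faithfully on each of these, so no such factor is virtually cyclic. We may therefore apply Theorem~\ref{thm:EL} to any $\Gamma$-ergodic probability measure $\mu$ on $X$.

If some $G_j$ equals $X$, then $\mu$ dominates a positive multiple of Haar measure, and by ergodicity $\mu$ is Haar measure. Otherwise every annihilator $M_j:=G_j^\perp\subseteq L$ is nonzero. It is invariant under some $u^m\in\Gamma'$ with $m\ge1$, so it spans $L$ over $\Q$. Thus $L$ is the increasing union of the groups $(n!)^{-1}M_j$, and $M_j$ has finite index in each of them because it has finite rank. Dually, $X$ is an inverse limit of finite-to-one extensions of $X/G_j$. Both operations preserve zero entropy. So $u^m$ has zero entropy for every $\mu_j$, and $u$ has zero entropy for $\mu$.

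Now decompose a $T$-invariant probability measure into $\Gamma$-ergodic components, and collect those equal to Haar measure. What remains is an integral of measures of zero entropy, so it has zero entropy. It is $T$-invariant because Haar measure is.
\end{proof}

To handle the zero entropy part, we use the fact that $T$ has many elements of small height. Counting disjoint translates in order to complement a positive entropy theorem is a strategy of Bourgain and Lindenstrauss \cite{BL,LindenstraussICM}.

\begin{lemma}\label{lem:zero}
Let $\nu$ be a $T$-invariant probability measure on $X$ for which $u$ has zero entropy. Then $\nu$-almost every point is tame.
\end{lemma}

\begin{proof}
Write $|u|_{w_0}=e^\lambda$ and put $\varepsilon:=\lambda/(16\delta)$. Since $L$ is discrete in $\A_L$, there is a compact neighbourhood $B$ of $0$ such that $(uB-B)\cap L=\{0\}$ and $|\eta_w|_w\le1$ for all $\eta\in B$ and all $w$. Choose a finite Borel partition $\mathcal P$ of $X$ such that the difference of any two points in one cell has a representative in $B$. Put $\mathcal P_n:=\bigvee_{j=0}^nu^{-j}\mathcal P$.

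Suppose that $x$ and $y$ lie in one cell of $\mathcal P_n$. For $0\le j\le n$, let $\eta^{(j)}\in B$ represent $u^j(x-y)$. Then $u\eta^{(j)}-\eta^{(j+1)}\in(uB-B)\cap L$, so $u^n\eta^{(0)}=\eta^{(n)}\in B$. Hence $x-y$ has a representative in
\[
 B_n:=\{\eta\in B:|\eta_{w_0}|_{w_0}\le e^{-\lambda n}\}.
\]

Put $M_n:=\lceil e^{2\varepsilon n}\rceil$, and consider the $M_n$ distinct rotations
\[
 s_m:=\frac{m+i}{m-i}\qquad(1\le m\le M_n).
\]
Let $S_n$ be the set of ratios $s_m/s_{m'}$ with $m\ne m'$. The height $H(a):=\prod_w\max\{1,|a|_w\}$ satisfies $H(a^{-1})=H(a)$, and $H(a/b)\le\max\{|a|,|b|\}^\delta$ for nonzero Gaussian integers $a,b$. Since
\[
 \frac{s_m}{s_{m'}}-1=\frac{2i(m'-m)}{(m-i)(m'+i)},
\]
we obtain
\begin{equation}\label{eq:height}
 H\bigl((t-1)^{-1}\bigr)\le(2M_n^2)^\delta\le8^\delta e^{\lambda n/4}\qquad(t\in S_n).
\end{equation}

Call $x$ \emph{$n$-isolated} if there is no $t\in S_n$ for which $tx$ and $x$ lie in the same cell of $\mathcal P_n$. If $Z$ is the set of $n$-isolated points in one cell, then the sets $s_m^{-1}Z$ are pairwise disjoint, so $\nu(Z)\le1/M_n$. At most $e^{\varepsilon n}$ cells have measure at least $e^{-\varepsilon n}$. The $n$-isolated points in these cells therefore have total measure at most $e^{-\varepsilon n}$.

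The entropy is zero, so by the Shannon--McMillan--Breiman theorem almost every $x$ lies in such a cell for all large $n$. By the Borel--Cantelli lemma, almost every $x$ is $n$-isolated for only finitely many $n$.

Fix such an $x$. For all large $n$ there is $t_n\in S_n$ such that $(t_n-1)x$ has a representative in $B_n$. Hence $x$ has a representative $\xi^{(n)}\in a_nB_n$, where $a_n:=(t_n-1)^{-1}$. The difference $b_n:=\xi^{(n)}-\xi^{(n+1)}$ lies in $L$. Estimating it at each place and using \eqref{eq:height}, we get
\[
 \prod_w|b_n|_w\le4^\delta e^{-\lambda n}H(a_n)H(a_{n+1})=O(e^{-\lambda n/2}).
\]
By the product formula, $b_n=0$ for all large $n$. So $\xi^{(n)}$ is eventually equal to a fixed $\xi$. As $|\xi_{w_0}|_{w_0}\le e^{-\lambda n}H(a_n)\to0$, we have $\xi_{w_0}=0$.

The closed subgroup $Y:=\{\xi\in\A_L:\xi_{w_0}=0\}$ is $\sigma$-compact and maps injectively to $X$. We have shown that its image has full measure, so $\nu$ lifts to a $T$-invariant Borel probability measure on $Y$.

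Finally, let $w$ lie above a split place of $K$, so that $\overline w\ne w$. Choose $a\in L$ with $|a|_w>1>|a|_{\overline w}$. Then $t:=a/\overline a\in T$ satisfies $|t|_w>1$. The law of $|\xi_w|_w$ on $[0,\infty)$ is invariant under multiplication by $|t|_w$, so it is concentrated at $0$. Almost surely this holds for all such $w$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity} for number fields]
We may assume that the measure has mass one. In the decomposition of Lemma~\ref{lem:dichotomy}, the zero entropy term is carried by the tame characters by Lemma~\ref{lem:zero}. Its coefficient must therefore be zero.
\end{proof}

\section{Rigidity over Euclidean fields}\label{sec:euclid}

In this section we prove Theorem~\ref{thm:rigidity} for a Euclidean field $F$. This is the step that admits transcendental distances. Put $E:=F(i)$ and $T:=T_F$. We shall use that
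\begin{equation}\label{eq:two}
 \text{every $z\in E$ with $|z|\le2$ is a sum of two elements of $T$.}
\end{equation}
For $z\ne0$ these elements are $\frac z{|z|}\bigl(\frac{|z|}2\pm i\sqrt{1-|z|^2/4}\bigr)$.

We regard $E$ as a vector space over $\Q(i)$. The previous section applies to each of its lines separately, and the following lemma forces the lines to behave alike.

\begin{lemma}\label{lem:subspace}
Let $\Lambda$ be a random $\Q(i)$-subspace of $E$ such that $u\Lambda$ has the same law as $\Lambda$ for every $u\in T$. Then almost surely $\Lambda=\{0\}$ or $\Lambda=E$.
\end{lemma}

\begin{proof}
Fix $u\in T$ and $n\ge1$, and let $V$ be the $\Q(i)$-span of $1,u,\ldots,u^n$. We claim that
\begin{equation}\label{eq:fill}
 \PP(1\in\Lambda\text{ and }u^n\in\Lambda)\le\PP(V\subseteq\Lambda).
\end{equation}
For $a,b\in\Q(i)$, put
\[
 h(a,b):=(1-bu)\sum_{j=0}^{n-1}a^ju^{n-1-j}\in V.
\]
Since $|u|=1$, we have $|1-\overline au|=|u-a|$, and so $|h(a,\overline a)|=|u^n-a^n|$. Thus $h(a,\overline a)$ is a rotation of $u^n-a^n$ by an element of $T$. By invariance,
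\begin{equation}\label{eq:blaschke}
 \PP(1\in\Lambda\text{ and }u^n\in\Lambda)\le\PP(u^n-a^n\in\Lambda)=\PP\bigl(h(a,\overline a)\in\Lambda\bigr)
\end{equation}
for every $a\in\Q(i)$.

Let $\varepsilon>0$. The space $V$ has only countably many subspaces. So there are proper subspaces $W_1,\ldots,W_m$ such that $\Lambda\cap V\in\{V,W_1,\ldots,W_m\}$ with probability at least $1-\varepsilon$. Let $\varphi_j$ be a nonzero linear form on $V$ that vanishes on $W_j$.

The coefficients of $h$, as a polynomial in $a$ and $b$, span $V$. Hence $\prod_j\varphi_j(h(a,b))$ is a nonzero polynomial. Such a polynomial cannot vanish at all the points $(a,\overline a)=(x+iy,x-iy)$ with $x,y\in\Q$. We may therefore choose $a$ so that $h(a,\overline a)$ lies in none of the $W_j$. For this $a$, the right-hand side of \eqref{eq:blaschke} is at most $\PP(V\subseteq\Lambda)+\varepsilon$. This proves \eqref{eq:fill}.

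The event on the right of \eqref{eq:fill} is contained in the event on the left, so the two agree almost surely. By Poincar\'e recurrence, almost surely on the event $1\in\Lambda$ there is some $n\ge1$ with $u^n\in\Lambda$. Hence, almost surely, $1\in\Lambda$ implies $u\in\Lambda$.

The same applies to $z^{-1}\Lambda$ for each nonzero $z\in E$. Since $E$ is countable, almost surely $u\Lambda\subseteq\Lambda$ for every $u\in T$. By \eqref{eq:two}, $T$ generates $E$ additively. So $\Lambda$ is almost surely an ideal of the field $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity} for Euclidean fields]
Let $\theta\in\widehat E$ be a random character whose law is $T$-invariant, and suppose that it is almost surely not tame. For $z\in E$, define a character of $\Q(i)$ by $\theta_z(a):=\theta(az)$. Call a character of $\Q(i)$ \emph{$\Q$-tame} if it is tame for the admissible pair $(\Q,\A_N)$, and put
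\[
 \Lambda:=\{z\in E:\theta_z\text{ is $\Q$-tame}\}.
\]
The $\Q$-tame characters form a group that is preserved by multiplication by $\Q(i)$. Hence $\Lambda$ is a $\Q(i)$-subspace, and its law is $T$-invariant. By Lemma~\ref{lem:subspace}, it is almost surely $\{0\}$ or $E$.

Suppose that the $T$-invariant event $\Lambda=E$ has positive probability, and condition on it. In the notation of Section~\ref{sec:number} with $K=\Q$, let $\ell(z)\in\A_{\Q(i)}$ be the representative of $\theta_z$ that vanishes above the split places. It is a Borel function of $\theta$. By uniqueness, $\ell$ is $\Q(i)$-linear, and $\ell(u)$ has the same law as $\ell(1)$ for every $u\in T$.

For each place $w$ of $\Q(i)$, take an absolute value $|\cdot|_w$ that satisfies the triangle inequality. By \eqref{eq:two},
\begin{equation}\label{eq:tight}
 \PP\bigl(|\ell(z)_w|_w>2\rho\bigr)\le2\,\PP\bigl(|\ell(1)_w|_w>\rho\bigr)\qquad(|z|\le2,\ \rho>0).
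\end{equation}
The right-hand side tends to $0$ as $\rho\to\infty$.

Let $w$ lie above a prime $p$, and let $z\in E$. For large $m$, \eqref{eq:tight} applies to $p^{-m}z$. Since $\ell(z)=p^m\ell(p^{-m}z)$ and $|p^m|_w\to0$, it follows that $\ell(z)_w=0$ almost surely.

At the infinite place, the identity $\ell(z)=m^{-1}\ell(mz)$ and \eqref{eq:tight} show that $\ell(z)_\infty\to0$ in probability as $z\to0$. Given $z\in E$, choose $a_n\in\Q(i)$ tending to $z$. Then $\ell(z)_\infty-a_n\ell(1)_\infty\to0$ in probability, so $\ell(z)_\infty=z\,\ell(1)_\infty$ almost surely.

Writing $\psi_\infty$ for the component of $\psi$ at infinity, we conclude that almost surely
\[
 \theta(z)=\psi(\ell(z))=\psi_\infty\bigl(z\,\ell(1)_\infty\bigr)\qquad(z\in E).
\]
This character extends continuously to $\C$, contrary to our assumption.

Thus $\Lambda=\{0\}$ almost surely. For $z\ne0$, the law of $\theta_z$ is then $T_\Q$-invariant and gives zero mass to the $\Q$-tame characters. By the number field case it is Haar measure, so $\E\,\theta(z)=\E\,\theta_z(1)=0$. These are the Fourier coefficients of Haar measure on $\widehat E$.
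\end{proof}

We record a consequence of independent interest. Crum \cite{Crum} proved it for measurable functions.

\begin{corollary}
Let $d\ge2$. Every positive definite function $\phi$ on $\R^d$ that depends only on the norm is continuous on $\R^d\setminus\{0\}$.
\end{corollary}

\begin{proof}
Let $r_n\to r>0$, and take a Euclidean field $F$ containing $r$ and every $r_n$. The restriction of $\phi$ to a coordinate copy of $F^2$ is the Fourier transform of a $T_F$-invariant measure. The tame part of this measure has a continuous transform. By Theorem~\ref{thm:rigidity}, the transform of the rest vanishes away from $0$. Hence $\phi(r_ne_1)\to\phi(re_1)$.
\end{proof}

\section{Transference}\label{sec:transfer}

In this section we replace a stationary colouring of $F^d$ by a continuous one. We first note that the continuous part of a stationary colouring is again a stationary colouring; compare \cite[Lemma~4.1]{OpenAI} and \cite[Section~4]{KKV}.

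\begin{lemma}\label{lem:project}
Let $G$ be a countable abelian group, and let $V\le G$ be embedded as a dense subgroup of a second countable locally compact abelian group $\widetilde V$. Let $\mathcal T\subseteq\widehat G$ be the set of characters whose restriction to $V$ extends continuously to $\widetilde V$. If $G$ has a stationary colouring with spectral measures $\sigma_c$, then it has one with the same densities and with spectral measures $\sigma_c|_{\mathcal T}$. If $V=G$, the new colouring extends to a continuous stationary colouring of $\widetilde V$.
\end{lemma}

\begin{proof}
Let $U_z$, for $z\in G$, be the translation operators on $L^2(\Omega)$. Let $\mathcal H$ be the closed subspace of those $g$ for which $\|U_zg-g\|_2\to0$ as $z\in V$ tends to $0$ in $\widetilde V$.

If the spectral measure of $g$ is carried by $\mathcal T$, then $g\in\mathcal H$ by dominated convergence. Conversely, if $g\in\mathcal H$, then $z\mapsto\langle U_zg,g\rangle$ extends from $V$ to a continuous positive definite function on $\widetilde V$. By Bochner's theorem and uniqueness, the spectral measure of $g$ is carried by $\mathcal T$. So the orthogonal projection $\Pi$ onto $\mathcal H$ is the spectral projection of $\mathcal T$. It commutes with translations, and $\Pi1=1$.

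The space $\mathcal H$ is closed under $g\mapsto\max\{\operatorname{Re}g,0\}$. If $g\ge0$, then $\max\{\operatorname{Re}\Pi g,0\}$ is at least as close to $g$ as $\Pi g$ is, so it equals $\Pi g$. Thus $\Pi$ preserves nonnegativity, and the variables $\Pi f_c(x)$ form the required colouring.

When $V=G$, the maps $x\mapsto\Pi f_c(x)$ are uniformly continuous into $L^2$, so they extend to $\widetilde V$. Nonnegativity, the sum over the colours and stationarity all pass to limits in $L^2$.
\end{proof}

For $d\ge3$ we cannot average over the whole rotation group, which is not amenable. Instead we average and project in one coordinate plane at a time. Hoff, Hu and Liu \cite[Section~2]{HHL} use coordinate planes in a similar way to study correlation functions.

\begin{theorem}\label{thm:transfer}
Let $(F,R)$ be an admissible pair, let $d\ge2$, and let $D_1,\ldots,D_k\subseteq(0,\infty)$. Put $C_c:=\{z\in F^d:\|z\|\in D_c\}$. If $F^d$ has a stationary colouring avoiding $(C_1,\ldots,C_k)$, then $R^d$ has a continuous stationary colouring with the same densities that avoids the closures of $C_1,\ldots,C_k$ in $R^d$.
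\end{theorem}

\begin{proof}
Let $V_j\subseteq F^d$ be the span of $e_1,\ldots,e_j$, and put
\[
 C_c^j:=\{z\in C_c:z_1,\ldots,z_j\ne0\},\qquad C_c^0:=C_c.
\]
For $j=1,\ldots,d-1$ in turn, we construct a stationary colouring of $F^d$ with the original densities that avoids $(C_c^j)_c$, and whose spectral measures are carried by characters that are tame on $V_{j+1}$.

At the start of step $j$ we have a colouring that avoids $(C_c^{j-1})_c$ and whose spectral measures are carried by characters tame on $V_{j-1}$. Let $W$ be the span of $e_j$ and $e_{j+1}$. Let $T_F$ act on $F^d$ by rotating $W$ and fixing the other coordinates.

Consider all stationary colourings that have the original densities, avoid $(C_c^{j-1})_c$, and have the same correlations on $V_{j-1}$ as the current colouring. Their laws form a nonempty compact convex set. The abelian group $T_F$ preserves this set, because it preserves each $C_c^{j-1}$ and fixes $V_{j-1}$ pointwise. By the Markov--Kakutani theorem it has a fixed point there.

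The spectral measures $\sigma_c$ of the fixed point are $T_F$-invariant. They are still carried by characters tame on $V_{j-1}$, since the correlations on $V_{j-1}$ determine their images in $\widehat{V_{j-1}}$.

Let $\sigma_c'$ be the restriction of $\sigma_c$ to the characters that are not tame on $W$. Take $z\in F^d$ with $z_j\ne0$, and write $z=z'+h$ with $z'\in W\setminus\{0\}$ and $h\perp W$. The function $\theta\mapsto\theta(h)$ is $T_F$-invariant, so it is a linear combination of bounded nonnegative invariant functions $\rho$. For each such $\rho$, Theorem~\ref{thm:rigidity} shows that the image of $\rho\,\sigma_c'$ in $\widehat W$ is a multiple of Haar measure. Therefore
\[
 \int\theta(z)\,d\sigma_c'(\theta)=\int\theta(z')\theta(h)\,d\sigma_c'(\theta)=0.
\]
So removing $\sigma_c'$ from $\sigma_c$ does not change $\phi_c(z)$ when $z_j\ne0$. Applying Lemma~\ref{lem:project} with $V=W$ and $\widetilde V=R^2$ completes step $j$.

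After the last step, the spectral measures are carried by tame characters of $F^d$. By Lemma~\ref{lem:project}, the colouring extends to a continuous stationary colouring of $R^d$. It avoids the closures of the sets $C_c^{d-1}$, and it remains to see that these closures contain $C_c$.

The circle $q=1$ in $R^2$ is a compact group. For $R=\A_N$, this is because each local circle is compact, and is integral at the finite places of odd residue characteristic. The infinite subgroup $T_F$ therefore contains elements other than $\pm1,\pm i$ arbitrarily close to $1$. If $z\in C_c$ has $z_a\ne0$ and $z_b=0$, rotating the $(a,b)$-plane by such an element makes both coordinates nonzero. Repeating this, we approximate $z$ in $R^d$ by points of $C_c$ with no zero coordinate.
\end{proof}

\section{The main theorem}\label{sec:main}

We now apply Theorem~\ref{thm:transfer} over a Euclidean field that contains enough of the forbidden distances.

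\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $D_c$ be the set of positive distances that do not occur in $A_c$. Choose a Euclidean field $F$ containing a countable dense subset of each $D_c$. Rational points are dense in the unit sphere, so $C_c:=\{z\in F^d:\|z\|\in D_c\}$ is dense in
\[
 \widetilde C_c:=\{z\in\R^d:\|z\|\in D_c\}.
\]
Restricting the partition to $F^d$ and applying Lemma~\ref{lem:stationary}(a) gives a stationary colouring avoiding $(C_c)_c$. Theorem~\ref{thm:transfer} gives a continuous stationary colouring of $\R^d$ avoiding $(\widetilde C_c)_c$. Lemma~\ref{lem:extract} then provides the sets $B_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:partition} turns every finite proper colouring into a measurable one with the same number of colours. Hence $\chi_D(\R^d)=\chi_D^{(m)}(\R^d)$.

For the densities, let $F$ be any Euclidean field containing a dense subset of $D$, and put $C:=\{z\in F^d:\|z\|\in D\}$. By Lemma~\ref{lem:stationary}(b), there is a stationary colouring avoiding $(C,\varnothing)$ whose first colour has density $\oa_D(F^d)$. As above, Theorem~\ref{thm:transfer} and Lemma~\ref{lem:extract} give a measurable subset of $\R^d$ with no distance in $D$ and with at least this upper density. Together with \eqref{eq:easy}, this shows that
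\begin{equation}\label{eq:Fdensity}
 \oa_D(F^d)=\oa_D(\R^d)=m_D(\R^d),
\end{equation}
as required.
\end{proof}

\section{A local--global principle}\label{sec:local-global}

In this section $K\subset\R$ is a number field and $d\ge2$. Let $\Sigma$ be the set of places $v$ at which $q$ is anisotropic, meaning that it has no nontrivial zero in $K_v^d$. Then $\Sigma\subseteq N$, and the local theory of quadratic forms \cite{OMeara} gives the following description.
\begin{itemize}
\item If $d=2$, then $\Sigma=N$.
\item If $d\in\{3,4\}$, then $\Sigma$ consists of the real places and the places above $2$ of odd degree.
\item If $d\ge5$, then $\Sigma$ consists of the real places.
\end{itemize}

Let $D$ be a set of positive distances that occur in $K^d$. Embed $K$ diagonally in $\A_\Sigma$, and join $x,y\in\A_\Sigma^d$ when $q(x-y)=r^2$ for some $r\in D$. Write $\chi_D^{(m)}(\A_\Sigma^d)$ for the least number of colours in a Haar measurable proper colouring of this graph.

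Reduction at an anisotropic place is a familiar way to colour $K^d$; see \cite{Woodall,Madore}. The next theorem says that these places, taken together, always give an optimal colouring.

\begin{theorem}\label{thm:local-global}
With this notation, $\chi_D(K^d)=\chi_D^{(m)}(\A_\Sigma^d)$.
\end{theorem}

We deduce it from the following refinement of Theorem~\ref{thm:transfer}.

\begin{lemma}\label{lem:anisotropic}
Let $D_1,\ldots,D_k$ be sets of positive distances that occur in $K^d$, and put
\[
 C_c:=\{z\in K^d:\|z\|\in D_c\},\qquad
 \widetilde C_c:=\{z\in\A_\Sigma^d:q(z)=r^2\text{ for some }r\in D_c\}.
\]
If $K^d$ has a stationary colouring avoiding $(C_c)_c$, then $\A_\Sigma^d$ has a continuous stationary colouring with the same densities avoiding $(\widetilde C_c)_c$.
\end{lemma}

\begin{proof}
A smooth quadric with a $K$-point satisfies weak approximation, so $C_c$ is dense in $\widetilde C_c$. When $d=2$ and $\Sigma$ is infinite, we also use here that the circle $q=r^2$ is integral at almost all $v\in\Sigma$, so that its adelic topology is the product topology. It is therefore enough to avoid $(C_c)_c$. For $d=2$ this is Theorem~\ref{thm:transfer}, so assume that $d\ge3$.

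Theorem~\ref{thm:transfer} gives a continuous stationary colouring of $\A_N^d$ avoiding $(C_c)_c$. Fix a nontrivial character $\psi=\prod_v\psi_v$ of the adeles of $K$ that is trivial on $K$, and write the correlations as
\[
 \phi_c(y)=\int_{\A_N^d}\psi(\xi\cdot y)\,d\sigma_c(\xi).
\]
Fix $c$ and $z\in C_c$. The spin group of $q$ is semisimple and simply connected, and it is split at every place outside $N$. By strong approximation \cite[Theorem~7.12]{PR}, $\Spin(K)$ is dense in $\Spin(\A_N)$. Hence $\phi_c$ vanishes on the orbit $\mathcal O:=\Spin(\A_N)z$.

Let $v\in N\setminus\Sigma$. This is a finite place, lying above a prime $p$, say. We claim that if the Fourier transform of a finite measure $\tau$ on $\A_N^d$ vanishes on $\mathcal O$, then so does the transform of its restriction to $\{\xi_v=0\}$.

Fix $y\in\mathcal O$ and an isotropic vector $e\in K_v^d$ with $e\cdot y_v\ne0$. Let $V$ be the orthogonal complement of a hyperbolic plane containing $e$. It is nondegenerate and has dimension $d-2\ge1$. The Eichler transformations
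\[
 g_s(x):=x+(x\cdot e)s-(x\cdot s)e-\tfrac12q(s)(x\cdot e)e\qquad(s\in V)
\]
are isometries with $g_s=g_{s/2}^2$, so they lie in the image of $\Spin(K_v)$. Replacing $y_v$ by $g_s(y_v)$ therefore gives another point of $\mathcal O$.

Consider the polynomial $s\mapsto\xi_v\cdot g_s(y_v)$ on $V$. There are three cases.
\begin{itemize}
\item If $\xi_v\in K_ve$, it is constant.
\item If $\xi_v\cdot e=0$ but $\xi_v\notin K_ve$, it is affine and nonconstant.
\item If $\xi_v\cdot e\ne0$, its quadratic part is a nonzero multiple of $q|_V$.
\end{itemize}
Fix a lattice $M\subset V$. In the last two cases, the average of $\psi_v(\xi_v\cdot g_s(y_v))$ over $s\in p^{-n}M$ tends to $0$ as $n\to\infty$, by orthogonality of characters and by the usual Gauss sum estimate respectively. Averaging the transform of $\tau$ in the same way and using dominated convergence, we obtain
\[
 \int_{\{\xi_v\in K_ve\}}\psi(\xi\cdot y)\,d\tau(\xi)=0.
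\]
Since $d\ge3$ and $y_v\ne0$, there are infinitely many isotropic lines $K_ve$ that are not orthogonal to $y_v$. The corresponding sets $\{\xi_v\in K_ve\setminus\{0\}\}$ are disjoint, so their masses tend to $0$ along any sequence of distinct lines. Hence the integral over $\{\xi_v=0\}$ vanishes, which proves the claim.

Apply the claim to the places of $N\setminus\Sigma$ one after another, and pass to the limit. We find that the restriction of $\sigma_c$ to
\[
 \{\xi:\xi_v=0\text{ for all }v\in N\setminus\Sigma\}
\]
has Fourier transform zero at $z$. These $\xi$ give exactly the characters of $K^d$ that extend continuously to $\A_\Sigma^d$. Lemma~\ref{lem:project}, with $G=V=K^d$ and $\widetilde V=\A_\Sigma^d$, now gives the required colouring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local-global}]
A proper colouring of $\A_\Sigma^d$ restricts to a proper colouring of $K^d$. For the converse, apply Lemmas~\ref{lem:stationary}(a), \ref{lem:anisotropic} and~\ref{lem:extract} in turn.
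\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}(i) and (ii)]
In both cases $\Sigma$ is the set of real places. The form $q$ represents every positive rational over every completion of $K$. By the Hasse--Minkowski theorem, every $r\in D$ therefore occurs as a distance in $K^d$.

Take a stationary colouring of $K^d$ from either part of Lemma~\ref{lem:stationary}, and apply Lemma~\ref{lem:anisotropic}. Restrict the result to the diagonal copy of $\R^d$ in $\A_\Sigma^d=(\R^d)^\Sigma$. Since $r^2\in\Q$, a real vector of length $r$ satisfies $q=r^2$ at every place of $\Sigma$. So the restriction is a continuous stationary colouring of $\R^d$ with the same densities and the same forbidden distances. Lemma~\ref{lem:extract} gives
\[
 \chi_D^{(m)}(\R^d)\le\chi_D(K^d)\qquad\text{and}\qquad m_D(\R^d)\ge\oa_D(K^d).
\]
The reverse inequalities are in \eqref{eq:easy}.
\end{proof}

To see that (ii) is sharp for $d=3$, suppose that $v$ is a place above $2$ of odd degree. Hamilton's quaternions over $K_v$ then form a division algebra whose residue field has characteristic $2$. A unit vector of $K^3$, regarded as a pure quaternion $x$, satisfies $x^2=-1$. So it is integral and reduces to $1$. An odd number of unit vectors therefore cannot sum to zero, and $\chi(K^3)=2$.

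\section{Planes over number fields}\label{sec:planes}

It remains to prove Theorem~\ref{thm:fields}(iii). In the plane, $\Sigma=N$ always contains infinitely many finite places. We show that these cannot help a colouring when their residue fields are large. Write $O_v$ for the ring of integers of $K_v$.

\begin{lemma}\label{lem:gap}
Let $v\in N$ be a finite place whose residue field has odd order $n$, and let $a\in O_v^\times$. The circle $q=a$ in $K_v^2$ is a nonempty subset of $O_v^2$. Its rotation-invariant probability measure $\mu$ satisfies $|\int\theta\,d\mu|\le2/\sqrt n$ for every nontrivial character $\theta$ of $O_v^2$.
\end{lemma}

\begin{proof}
Identify $O_v^2$ with the ring of integers $O$ of the unramified extension $K_v(i)$, so that $q$ is the norm. The first assertion is then standard. Let $\varpi$ be a uniformizer. By Hensel's lemma, $\mu$ reduces modulo $\varpi$ to the uniform measure on a circle with $n+1$ points in the residue plane.

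If $\theta$ is trivial on $\varpi O$, its sum over this finite circle is a Kloosterman sum up to sign, and has absolute value at most $2\sqrt n$ \cite{MMST}. The bound follows.

Otherwise, let $j\ge1$ be largest such that $\theta$ is nontrivial on $\varpi^jO$. For $s\in O_v$, the rotation $t_s:=(1+i\varpi^js)/(1-i\varpi^js)$ is congruent to $1+2i\varpi^js$ modulo $\varpi^{j+1}$. Thus
\[
 \theta(t_sz)=\theta(z)\,\theta(2i\varpi^jsz)\qquad(z\in O).
\]
The average over $s$ is zero unless $\theta(2i\varpi^jsz)=1$ for all $s$. The residues of the points $z$ with this property form a proper subspace of the residue plane, which meets the finite circle in at most two points. Hence $|\int\theta\,d\mu|\le2/(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}(iii)]
Put $k_0:=\chi_D(\R^2)$ and $\alpha:=\oa_D(\R^2)$. As $D$ is finite and nonempty, $k_0<\infty$ and $0<\alpha<1$. Choose an integer $P\ge2$, at least as large as every prime dividing the numerator or denominator of $r^2$ for some $r\in D$, such that $\lambda:=2/\sqrt{P+1}$ satisfies
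\begin{equation}\label{eq:P}
 \lambda\le\alpha\qquad\text{and}\qquad\lambda(k_0-2)<1.
\end{equation}
For $D=\{1\}$ we have $k_0\le7$. Also $\alpha\ge\pi/(8\sqrt3)>1/5$, by placing open discs of radius $1/2$ on a triangular lattice of side $2$. So $P=100$ works in this case.

Let $N_f$ be the set of finite places in $N$. By hypothesis, they all lie above primes greater than $P$. For $r\in D$, Lemma~\ref{lem:gap} therefore applies with $a=r^2$ at each $v\in N_f$. In particular $r^2$ is represented by $q$ over every completion, so $r$ occurs as a distance in $K^2$.

Let $U:=\prod_{v\in N_f}O_v^2$, with its Haar probability measure. Let $\mu_r$ be the product over $v\in N_f$ of the measures on the circles $q=r^2$. By Lemma~\ref{lem:gap}, every nontrivial Fourier coefficient of $\mu_r$ has absolute value at most $\lambda$.

Take a stationary colouring of $K^2$ from either part of Lemma~\ref{lem:stationary}. Let $(f_c)$ be the colouring of $\A_N^2$ given by Lemma~\ref{lem:anisotropic}, in a jointly measurable version as in Appendix~\ref{app:extract}. Embed $\R^2$ diagonally at the real places, and put
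\[
 g_c(x):=\int_Uf_c(x,y)\,dy\qquad(x\in\R^2).
\]
This is a stationary colouring of $\R^2$ with the same densities.

Suppose that $\|x-x'\|=r\in D$ and that colour $c$ avoids this distance. Write $g:=g_c(x)$ and $g':=g_c(x')$. Almost surely,
\[
 \iint f_c(x,y)f_c(x',y+z)\,dy\,d\mu_r(z)=0.
\]
Expand the left-hand side in characters of $U$. The trivial character contributes $gg'$. Since $0\le f_c\le1$, Parseval's identity and the Cauchy--Schwarz inequality bound the remaining terms by $\lambda\sqrt{(g-g^2)(g'-g'^2)}$. Hence, almost surely,
\begin{equation}\label{eq:mixing}
 g_c(x)g_c(x')\le\lambda^2\bigl(1-g_c(x)\bigr)\bigl(1-g_c(x')\bigr).
\end{equation}

We first treat colourings. Suppose that $K^2$ has a proper $k$-colouring with $k<k_0$, and apply the construction to it. Given a finite subset of $\R^2$, fix an outcome for which \eqref{eq:mixing} holds on all its edges and for all colours. Give each point $x$ a colour $c$ with $g_c(x)\ge1/k$. If two adjacent points received the same colour, then \eqref{eq:mixing} would give $\lambda(k-1)\ge1$, contrary to \eqref{eq:P}. So every finite subgraph of the plane is $k$-colourable. By the de Bruijn--Erd\H{o}s theorem $k_0\le k$, a contradiction. Thus $\chi_D(K^2)=\chi_D(\R^2)$.

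For the densities, apply the construction to a stationary independent set in $K^2$ of density $\oa_D(K^2)$. Restrict $g_1$ to $F^2$, where $F$ is a Euclidean field containing $D$. By \eqref{eq:Fdensity}, $\oa_D(F^2)=\alpha$.

We use an exchange argument familiar from products of vertex-transitive graphs \cite{Zhang}. Let $A$ be a stationary random independent subset of $F^2$, and let $\partial A$ be its set of neighbours. By Lemma~\ref{lem:stationary}(b), there is a stationary random independent set $J$ of density $\alpha$, which we sample independently of $A$. The set $A\cup(J\setminus(A\cup\partial A))$ is stationary and contains no edge, so its density is at most $\alpha$. Rearranging gives
\begin{equation}\label{eq:exchange}
 (1-\alpha)\,\PP(0\in A)\le\alpha\,\PP(0\in\partial A).
\end{equation}

For $0<s<1$, put $A_s:=\{x\in F^2:g_1(x)>\alpha+(1-\alpha)s\}$. If $x\in A_s$ and $x'$ is adjacent to $x$, then \eqref{eq:mixing} and $\lambda\le\alpha$ give
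\[
 g_1(x')\le\lambda^2\,\frac{1-g_1(x)}{g_1(x)}\le\alpha\bigl(1-g_1(x)\bigr)<\alpha(1-s).
\]
So $A_s$ contains no edge, and \eqref{eq:exchange} yields
\[
 (1-\alpha)\,\PP\bigl(g_1(0)>\alpha+(1-\alpha)s\bigr)\le\alpha\,\PP\bigl(g_1(0)<\alpha(1-s)\bigr).
\]
Integrating over $s\in(0,1)$ gives $\E(g_1(0)-\alpha)^+\le\E(\alpha-g_1(0))^+$. Therefore $\oa_D(K^2)=\E g_1(0)\le\alpha$. The theorem now follows from \eqref{eq:easy} and Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Extracting a measurable colouring}\label{app:extract}

We sample the stationary colouring as in \cite{OpenAI,KKV}, and then repair a null set by the method of Davies \cite[Lemma~B.1]{Davies}. Haar measure is denoted by $|\cdot|$.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
By uniform continuity and separability, there are Borel maps $\pi_n:G\to G$ with countable range such that $\|f_c(\pi_nx)-f_c(x)\|_2\le2^{-n}$ for all $x$ and $c$. For each $x$, the variables $f_c(\pi_nx)$ converge almost surely to $f_c(x)$. Replacing $f_c(x)$ by their upper limit gives a jointly measurable version of the colouring.

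Choose a countable dense subset $C_c'$ of each $C_c$. By Fubini's theorem, almost every outcome has the following two properties. First, $\sum_cf_c(x)=1$ for almost every $x$. Second, for each $c$ and each $z\in C_c'$, we have $f_c(x)f_c(x+z)=0$ for almost every $x$. If $G=\R^d$, Fatou's lemma also shows that
\[
 \limsup_{n\to\infty}\frac1{(2n)^d}\int_{[-n,n]^d}f_1(x)\,dx\ge\E f_1(0)
\]
with positive probability. Fix an outcome with all these properties.

Let $A_c$ be the set of $x$ for which $c$ is the least index with $f_c(x)>0$. These sets are disjoint and their union is conull. When $G=\R^d$, the set $A_1$ has the required upper density. We have $|A_c\cap(A_c-z)|=0$ for $z\in C_c'$. Since translation is continuous in $L^1_{\mathrm{loc}}$, the same holds for all $z\in C_c$.

Let $(U_n)$ be a decreasing base of compact neighbourhoods of $0$. The functions
\[
 x\longmapsto\frac{|A_c\cap(x+U_n)|}{|U_n|}
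\]
converge to the indicator of $A_c$ in $L^1_{\mathrm{loc}}$. After passing to a subsequence, they converge almost everywhere for every $c$. Let $A_c^*$ be the set of points at which the limit is $1$. The sets $A_c^*$ are disjoint, each differs from $A_c$ by a null set, and their union $A^*$ is conull. If $x$ and $x+z$ both lie in $A_c^*$, then $|A_c\cap(A_c-z)|>0$. Hence $(A_c^*-A_c^*)\cap C_c=\varnothing$.

Let $S\subset G$ be finite. For large $n$, most $y\in U_n$ have the property that $S+y\subseteq A^*$ and that $x+y\in A_c^*$ whenever $x\in S\cap A_c^*$. Fix such a $y$, and give $x\in S$ the colour $c$ for which $x+y\in A_c^*$. This colouring of $S$ respects all the constraints and agrees with the partition $(A_c^*)$ on $S\cap A^*$.

By compactness of $[k]^G$, there is a colouring of $G$ that respects all the constraints and extends the partition $(A_c^*)$. Its colour classes $B_c$ differ from the $A_c^*$ only inside the null set $G\setminus A^*$, so they are measurable.
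\end{proof}

\end{document}
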